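\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title{Arbitrarily large Dehn functions inside a hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a hyperbolic, 3--dimensional, $\CAT(0)$ cubical group which contains, for every recursive function $f$, a finitely presented subgroup whose Dehn function dominates $f$. Neither the growth nor the dimension can be improved. The same group contains a finitely presented subgroup with unsolvable membership problem.
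\end{abstract}

\maketitle

\section{Introduction}

Non-positive curvature gives tight control over the word problem. The Dehn function of a $\CAT(0)$ group is at most quadratic, and that of a hyperbolic group is linear \cite{BH}. Finitely presented subgroups need not inherit these bounds. Bridson \cite[Question 10.7]{Br07} asked whether one function bounds the Dehn functions of all finitely presented subgroups of $\CAT(0)$ groups, and Gersten asked the same about finitely presented linear groups (see \cite[\S1.1]{KMS}).

Subgroups of $\CAT(0)$ groups with polynomial and exponential Dehn functions appear in \cite{BBMS97}, and a dense set of power functions is realized in \cite{BFo}. The largest examples we know of are those of Brady and Tran \cite{BT}, who obtain every finite tower of exponentials inside $\CAT(0)$ groups of dimension $4$. For subgroups of right-angled Artin groups, exponential Dehn functions are known \cite{Br13}. Brady \cite{Bra} found the first finitely presented, non-hyperbolic subgroup of a hyperbolic group. It is the kernel of a map to an abelian group, and finitely presented kernels of this kind in hyperbolic groups satisfy polynomial isoperimetric inequalities \cite{GS,LI,KLS}. We know of no earlier subgroup of a hyperbolic group with superpolynomial Dehn function. Section~6 of \cite{BT} asks whether superexponential Dehn functions occur inside 3--dimensional, relatively hyperbolic, hyperbolic or cubical groups, or inside right-angled Artin groups, and whether Ackermannian growth can be reached.

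We show that all of this happens, and that a single ambient group suffices.

\begin{main}
There is a hyperbolic group $\Gamma$, the fundamental group of a compact, non-positively curved, $3$--dimensional cube complex, with the following property. For every recursive function $f$ there is a finitely presented subgroup of $\Gamma$ whose Dehn function dominates $f$.
\end{main}

The growth is best possible, since a finitely presented subgroup of a $\CAT(0)$ group has solvable word problem and hence recursive Dehn function. So is the dimension. In dimension $2$, finitely presented subgroups of hyperbolic groups are hyperbolic \cite{Ge}, and those of $\CAT(0)$ groups have at most quadratic Dehn function \cite[Corollary 1.3]{KP}. The property passes to a right-angled Artin group and to some $\mathrm{SL}_n(\Z)$, so the questions of Bridson and Gersten both have negative answers. We also find a finitely presented subgroup of $\Gamma$ with unsolvable membership problem; for direct products of hyperbolic groups such subgroups were constructed in \cite{BBMS00}. Unlike \cite{BT}, we bound our Dehn functions from below and do not compute them exactly.

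The subgroups are modelled on fibre products. Let $G$ be a group of type $F_3$ containing every finitely presented group. Its existence was proved recently by Bartholdi and Mikhailov \cite{BM}, and in a stronger form in \cite{OAI}. If $X$ is a Rips complex \cite{Ri} for $G$, then the fibre product over $G$ of $\pi_1X$ and a free group is finitely presented \cite{BBMS00,BHMS}. For a finitely presented $H\le G$ it contains the Mihailova subgroup \cite{Mi} associated to $H$. This subgroup is highly distorted when relations of $H$ have much smaller area in $G$ than in $H$. (Area distortion is used in \cite{BBD} to produce large $2$--dimensional Dehn functions.) As in \cite[III.$\Gamma$.6.20]{BH} and \cite{BT}, an amalgam over the distorted subgroup has large Dehn function.

The main difficulty is to remove the flats from the product of $X$ with a graph while keeping the subgroup finitely presented. We use two operations. \emph{Thickening} branches $X$ along its hyperplanes, in the manner of Davis' construction of buildings \cite{Da}, and yields a complex covered by copies of $X$ called apartments. \emph{Coded doubling} joins two copies of this complex along the apartments belonging to a Reed--Solomon code \cite{RS}. Every short path lies in many of the chosen apartments, which gives finite presentability. No long geodesic lies in two of them, which gives hyperbolicity. The idea of branching a product to destroy its flats is due to Brady \cite{Bra}.

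Section~2 collects background. Section~3 constructs the Rips complexes and Section~4 the ambient group. Section~5 defines the subgroups, proves that they are finitely presented and estimates their Dehn functions. Section~6 completes the proof and lists some questions.

\section{Background}

\subsection{Dehn functions and subgroup distortion}

We say that $g$ \emph{dominates} $f$, written $f\preceq g$, if $f(x)\le Lg(Lx)+Lx$ for some $L$ and all $x\geq1$. We write $f\sim g$ if each dominates the other. Word length, area and the Dehn function of a group $A$ are denoted by $|\cdot|_A$, $\Area_A$ and $\delta_A$. A change of finite presentation alters area by a bounded factor and a term linear in the length. The letter $L$ denotes a constant which may change from line to line.

\begin{thm}[quoted results]\label{quoted}\leavevmode
\begin{enumerate}
\item \cite[Theorem B]{BM}, \cite{OAI} Some group of type $F_3$ contains every finitely presented group.
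\item \cite[Theorem 4.18]{KMS} Every recursive function is dominated by the Dehn function of a finitely presented group whose word problem is solvable in polynomial time.
\item \cite{BORS} A finitely generated group with word problem in $\mathrm{NP}$ embeds in a finitely presented group with polynomially bounded Dehn function.
\item \cite[Theorem B]{BHMS} Let $A_1\to Q$ and $A_2\to Q$ be surjections from finitely presented groups to a group of type $F_3$. If one kernel is finitely generated, then the fibre product is finitely presented.
\end{enumerate}
\end{thm}

Fix a group $G$ as in (1). Fix a finite symmetric generating set $S\not\ni 1$, large enough that $G$ is presented by the relations $ss^{-1}=1$ and those relations $s_1s_2s_3=1$ which hold in $G$.

\begin{lem}[area distortion]\label{area}
Let $f$ be recursive with $f(n)\ge n$. There are a finitely presented subgroup $H=\langle u,v\rangle$ of $G$ and words $w_n$ in $u,v$, trivial in $H$, such that $|w_n|+\Area_G(w_n)$ is polynomially bounded and $\Area_H(w_n)\ge f(n)$ for all large $n$.
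\end{lem}

\begin{proof}
Apply Theorem~\ref{quoted}(2) to $nf(n)$. We obtain $H_0=\langle h_1,\dots,h_m\rangle$ and null words $w_n$ of length $O(n)$ whose area is at least $nf(n)/L$ for large $n$. The standard HNN extension
\[
H=\langle H_0*F(u,y),\,v \mid v^{-1}uv=y,\ \ v^{-1}(y^{-i}uy^i)v=h_iu^{-i}yu^i\ \ (1\le i\le m)\rangle
\]
is generated by $u$ and $v$, and its associated subgroups are free on the displayed elements. So both boundary words of a $v$--annulus in a van Kampen diagram are freely trivial, and a minimal diagram for $w_n$ has no $v$--cells. Retracting onto $H_0$ shows that $w_n$ has the same area in this presentation as in $H_0$. Rewritten in $u,v$, it has area at least $f(n)$ for large $n$.

By Theorem~\ref{quoted}(3), $H_0$ embeds in a group $H_1$ with polynomially bounded Dehn function. Embed the finitely presented group $H*_{H_0}H_1$ in $G$.
\end{proof}

The next three estimates are standard.

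\begin{lem}[length estimates]\label{lengths}\leavevmode
\begin{enumerate}
\item Let $A$ be finitely generated and let $A\to G$ be onto with finitely generated kernel $N$. There is $L$ such that $|w|_N\le L^{|w|+\Area_G(w)}$ for every word $w$ in the generators of $A$ which represents an element of $N$.
\item Let $H=\langle u,v\mid\mathcal R\rangle$ be a finite presentation, $F=F(u,v)$, and $M=\{(x,y)\in F\times F: x=_Hy\}$. Then $M$ is generated by $(u,u)$, $(v,v)$ and the $(r,1)$ with $r\in\mathcal R$. Moreover $|(w,1)|_M\ge\Area_H(w)$ whenever $w=_H1$.
\item Let $K=K_1*_CK_2$ with $K_1,K_2$ finitely presented and $C$ finitely generated. Then $K$ is finitely presented, and there is a non-decreasing $\delta\sim\delta_K$ such that $|g|_C\le\delta(|g|_{K_1}+|g|_{K_2}+2)$ for all $g\in C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Present $G$ on the generators of $A$. Cutting open a van Kampen diagram writes $w$ as a product of $\Area_G(w)$ conjugates of relators, with conjugators of length $O(|w|+\Area_G(w))$. The relators lie in $N$, and conjugation by a generator multiplies length in $N$ by a bounded factor.

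(2) The generators are Mihailova's \cite{Mi}. If $(x,y)$ is a product of $m$ of them, then $xy^{-1}$ is a product of at most $m$ conjugates of relators.

(3) Join presentation complexes of $K_1$ and $K_2$ by an edge $t$, and add a $2$--cell for each generator of $C$ identifying its two copies. Let $\delta$ be the Dehn function of this complex. If $g_i$ is a shortest word for $g$ in $K_i$, then a diagram for $g_1tg_2^{-1}t^{-1}$ contains a $t$--corridor which spells $g$ in the generators of $C$.
\end{proof}

\subsection{$\CAT(0)$ geometry}

We use the link conditions for cube complexes and piecewise hyperbolic $2$--complexes \cite[II.5]{BH}. A map of non-positively curved cube complexes which embeds each link as a full subcomplex is a local isometry, and so is $\pi_1$--injective on each component. A graph of such complexes whose attaching maps are local isometries is again non-positively curved.

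\begin{thm}[hyperbolic groups]\label{hyp}\leavevmode
\begin{enumerate}
\item \cite{Ag,HW} Let $A$ be a hyperbolic group which is the fundamental group of a compact, non-positively curved cube complex. Then quasiconvex subgroups of $A$ are separable, a finite index subgroup of $A$ embeds in a right-angled Artin group, and $A$ embeds in some $\mathrm{SL}_n(\Z)$.
\item \cite{BF,Ka} Consider a finite graph of hyperbolic groups with quasiconvex edge groups. If no nontrivial element fixes two distinct edges of the Bass--Serre tree, then its fundamental group is hyperbolic.
\end{enumerate}
\end{thm}

\subsection{Labelled complexes}

A \emph{labelling} of a square complex $Z$ assigns to each oriented edge $e$ an element $\lambda(e)\in S\cup\{1\}$, so that $\lambda(\bar e)=\lambda(e)^{-1}$ and the product around each square is trivial in $G$. An \emph{$s$--edge} is an oriented edge with label $s\in S$. Edges with label $1$ are \emph{horizontal}, and $Z^h$ is the graph formed by all vertices and the horizontal edges.

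The \emph{level cover} $\overline Z\to Z$ has vertex set $Z^{(0)}\times G$, and a lift of $e$ runs from level $g$ to level $g\lambda(e)$. It may be disconnected. We identify $Z^h$ with its lift at level $1$. A pair of spaces is \emph{$1$--connected} if every component meets the subspace and every path with endpoints in the subspace is homotopic into it. Homotopies of paths fix endpoints unless they are called free.

\section{The Rips complexes}

In this section we build a version of the Rips construction which survives the deletion of a hyperplane. We then describe the relations among its horizontal edges. Rips constructions using square complexes go back to \cite{HW}.

\begin{defn}[Rips complex]
A compact labelled square complex with simplicial links is a \emph{Rips complex} if the following hold at each vertex $y$, for each $s\in S$.
\begin{enumerate}
\item[(R1)] Join two $s$--edges issuing from $y$ if they span a corner of a square whose other two sides are horizontal. The resulting graph has at least three vertices, and it remains connected after the removal of any one vertex.
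\item[(R2)] Each horizontal edge $a$ issuing from $y$ lies in squares $ax'\bar a'\bar x$, with $a'$ horizontal and $x,x'$ $s$--edges, for at least two different $x$.
\item[(R3)] For each relation $s_1s_2s_3=1$ there are two squares which read $s_1,s_2,s_3,1$ starting from $y$, and whose initial corners have no half-edge in common.
\end{enumerate}
\end{defn}

Finite covers of Rips complexes are Rips complexes.

\begin{lem}[deleting hyperplanes]\label{robust}
Let $Z$ be a Rips complex of valence at most $d$, and put $c_0=4d+1$. Let $\mathcal H$ be a possibly empty union of hyperplanes which is dual to at most one half-edge at each vertex. Delete from $Z$ the open edges and squares meeting $\mathcal H$, to obtain $Z'$. The following hold in $Z'$.
\begin{enumerate}
\item An $s$--edge issues from every vertex. If $x,x'$ are two of these, then $\bar xx'$ is homotopic to a horizontal path of length at most $2d$.
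\item If $a$ is horizontal and $x,x'$ are $s$--edges issuing from its initial and terminal vertices, then $\bar xax'$ is homotopic to a horizontal path of length at most $c_0$.
\item The pair $(\overline{Z'},Z'^h)$ is $1$--connected.
\end{enumerate}
Moreover, every hyperplane of $\overline Z$ meets $Z^h$.
\end{lem}

\begin{proof}
A square spanned at a vertex by two edges of $Z'$ lies in $Z'$. So (R1) gives (1). One of the two squares in (R2) lies in $Z'$, and together with (1) it gives (2).

By (1), every component of $\overline{Z'}$ meets level $1$. Call two paths from a vertex equivalent if one is homotopic to the other followed by a horizontal path. By (1) and (2), the class of a path depends only on the word in $S$ that it spells. We may insert at any vertex a backtrack $x\bar x$, or the boundary of one of the two squares in (R3), without changing the homotopy class. So the equivalence class depends only on the element of $G$ spelled. This proves (3).

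Finally, by (R1) each non-horizontal edge is opposite a horizontal edge in some square. By (R2) each horizontal edge of $\overline Z$ at level $g$ is opposite one at level $gs$, for any $s\in S$. The last assertion follows.
\end{proof}

The next lemma removes short loops from a link by a cyclic covering, as in \cite{BMi} and \cite[\S5.1]{BT}.

\begin{lem}[existence]\label{exist}
For each $m\geq 8$ there is a Rips complex $X_0$ with one vertex, whose link has girth at least $5$, and which has $m$ \emph{spare} edges with each label in $S\cup\{1\}$. The spare edges are distinct, and their ends are pairwise at distance at least $5$ in the link.
\end{lem}

\begin{proof}
Take $m$ edge \emph{types} for each label. Each type has two orientations, with inverse labels. A \emph{template} is a square whose sides are oriented types, with four distinct underlying types. For each $s\in S$, arrange all oriented types with label $s$ in a cycle in which neighbours have distinct underlying types, and choose a template as in (R1) for each neighbouring pair. Choose further templates to satisfy (R2) and (R3). Let $\Lambda$ be the graph whose vertices are the oriented types and whose edges are the corners of templates. It has no loops, and the four corners of a template are pairwise disjoint edges.

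Given integers $n_{\tau,j}$ and a prime $p$, let $X_0$ have edges $(\xi,i)$ and squares $(\tau,i)$, where $\xi$ is a type, $\tau$ is a template and $i\in\Z/p$. The $j$th side of $(\tau,i)$ has index $i+n_{\tau,j}$. Then (R2) and (R3) hold. The link is a $\Z/p$--cover of $\Lambda$, in which a corner shifts the index by $n_{\tau,j+1}-n_{\tau,j}$.

The total shift along a path in $\Lambda$ is a linear form in the $n_{\tau,j}$. This form is zero only if, for each template, the $1$--chain of the path has equal coefficients on all four corners. A reduced path of length between $1$ and $4$ has nonzero chain, because $\Lambda$ has no loops, and it cannot consist of four disjoint edges. So its form is nonzero. The cycles chosen for (R1) use one corner of each of their templates, so their forms are also nonzero. Choose the $n_{\tau,j}$, and then $p$, so that none of these finitely many forms vanishes modulo $p$.

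The link now has girth at least $5$, and the edges of index $0$ serve as spare edges. Each chosen cycle has connected preimage, which is a cycle through all the $s$--edges. This gives (R1).
\end{proof}

\noindent\emph{The complexes $X$, $X_\Omega$ and $X^*$.}
For each $b=(s,i,j)\in S\times\{1,2\}^2$, attach to $X_0$ a loop $b$ with label $s$ and a horizontal loop $b^\circ$. Then attach
\begin{itemize}
\item two squares $ba=xb^\circ$ and two squares $ab=b^\circ x$, with $a$ horizontal and $x$ an $s$--edge;
\item for each $s'\in S$, two squares $xb^\circ=b^\circ x'$, with $x,x'$ both $s'$--edges.
\end{itemize}
Here all the edges $a,x,x'$ are spare, and none is used twice; this is possible for large $m$. Call the result $X$, let $d$ be its valence, and let $O\subset X$ be the rose formed by the edges $b$.

The squares attached for $b$ form a cylinder $J_b\times[0,1]$, where $J_b$ is a graph with two vertices $b,b^\circ$. So $X$ is a graph of spaces over $O$. For an immersion $\Omega\to O$ of a finite connected graph, let $X_\Omega$ be the pullback. It has a copy of $X_0$ for each vertex of $\Omega$ and a cylinder for each edge, and it contains $\Omega$. The map $X_\Omega\to X$ is a local isometry. Also $X_\Omega$ is a Rips complex: the first four squares join $b$ and $\bar b$ to two old vertices each of the graphs in (R1), and the others give (R2) for $b^\circ$.

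Finally, put
\[
X^*=X^1\cup (O\times[0,1])\cup X^2,\qquad X^*_\Omega=X_\Omega^1\cup(\Omega\times[0,1])\cup X_\Omega^2,
\]
where the superscripts denote two copies. The new edge of $X^*$ is called $t$ and has label $1$. The map $X^*_\Omega\to X^*$ is a local isometry. In a link of $X^*$, the edges not coming from $X_0$ form a forest which meets the link of $X_0$ only in ends of spare edges. So every cycle lies in the link of $X_0$ or contains a path in it between two such ends. Thus \emph{the links of $X^*$ have girth at least $5$}.

\begin{defn}[transport]
Let $Z'$ be as in Lemma~\ref{robust}. An \emph{$s$--transport} on $Z'$ consists of an $s$--edge $x(y)$ issuing from each vertex $y$ and a map $\phi_s\colon Z'^h\to Z'^h$. The map sends $y$ to the end of $x(y)$. It sends an edge $a$ from $y$ to $y'$ to a path of length at most $c_0$ which is homotopic in $Z'$ to $\overline{x(y)}\,a\,x(y')$. For a word $\omega=s_1\cdots s_n$ in $S$ we put $\phi_\omega=\phi_{s_n}\circ\dots\circ\phi_{s_1}$.
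\end{defn}

Transports exist by Lemma~\ref{robust}. Fix transports $\phi_s$ on $X_0$. Extend them to $X$ by sending $b^\circ$ to a path $\nu b^\circ\nu'$ with $\nu,\nu'$ in $X_0$, using one of the squares $xb^\circ=b^\circ x'$. These lift to every finite cover $Z$ of every $X_\Omega$, and we keep the name $\phi_s$.

Given an integer $c$, let $R$ be the finite set of horizontal edge loops of length at most $c$ which are null-homotopic in $Z$. Let $Z^h(n)$ be $Z^h$ with discs attached along the loops $\phi_\omega(r)$, for $r\in R$ and $|\omega|\le n$. Note that $\phi_s$ extends to a map $Z^h(n)\to Z^h(n+1)$.

\begin{lem}[relations]\label{relations}
There is $c\ge4c_0^2$, independent of $\Omega$ and $Z$, such that every horizontal loop which is null-homotopic in $Z$ is null-homotopic in some $Z^h(n)$.
\end{lem}

\begin{proof}
First let $\Omega$ be a segment mapping to $b$, and write $X_b$ for $X_\Omega$. Let $\Phi=\pi_1X_b^h$ and let $N$ be the kernel of $\pi_1X_b\to G$. By Lemma~\ref{robust}(3), $N=\Phi/\mathcal K$ for some $\mathcal K$, so $N$ is finitely generated. The map $\phi_s$ fixes the vertices, and on $N$ it induces conjugation by an $s$--edge. The fibre product of $\pi_1X_b$ and the free group $F(S)$ over $G$ is therefore
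\[
N\rtimes F(S)=\langle\,\Phi,S\mid s^{-1}gs=\phi_s(g)\ \ (g\in\Phi,\ s\in S),\ \ \mathcal K\,\rangle .
\]
By Theorem~\ref{quoted}(4) we may replace $\mathcal K$ here by a finite subset $R_b$. Enlarge $R_b$ so that each $\phi_{s^{-1}}\phi_s$ agrees modulo $R_b$ with an inner automorphism. Let $N'$ be the quotient of $\Phi$ by all the $\phi_\omega(R_b)$. The $\phi_s$ induce automorphisms of $N'$, and $N'\rtimes F(S)$ has the same presentation. Hence $N'=N$. Choose $c\geq 4c_0^2$ bounding the lengths of the elements of the finitely many sets $R_b$.

For general $\Omega$, the level cover $\overline{X}_\Omega$ is a graph of spaces over $\Omega$, with connected vertex spaces $\overline X_0$ and connected edge spaces $\overline J_b$. Apply van Kampen's theorem with the edges $b^\circ$ as stable letters. Each resulting relation among the horizontal edges comes from one of the maps $X_b\to X_\Omega$. This proves the lemma for $X_\Omega$. For a cover $Z$, lift the null-homotopy; each lift of $\phi_\omega(r)$ is the image under $\phi_\omega$ of a lift of $r$.
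\end{proof}

Fix this $c$ for the rest of the paper.

\begin{lem}[comparing transports]\label{compare}
Let $Z$ be a finite cover of $X_\Omega$.
\begin{enumerate}
\item A horizontal loop $\gamma$ is freely homotopic to $\phi_{s^{-1}}\phi_s(\gamma)$ in $Z^h(0)$.
\item Let $\phi'_s$ be transports on a subcomplex $Z'$ as in Lemma~\ref{robust}, let $\gamma$ be a horizontal loop in $Z'$, and let $|\omega|=n\ge1$. Then $\phi'_\omega(\gamma)$ and $\phi_\omega(\gamma)$ are freely homotopic in $Z^h(n-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider (2) with $\omega=s$. For each vertex $y$, join $\phi_s(y)$ to $\phi'_s(y)$ by a horizontal path of length at most $2d$ homotopic to $\overline{x(y)}x'(y)$. Each edge $a$ of $\gamma$ then gives a loop formed by $\phi_s(a)$, $\phi_s'(a)$ and two of these paths, and this loop belongs to $R$. The same argument proves (1), with loops of length at most $c_0^2+4d+1$.

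If $\omega=\omega's$ with $n\ge2$, then $\phi'_\omega(\gamma)$ is freely homotopic to $\phi_s\phi'_{\omega'}(\gamma)$ in $Z^h(0)$. Now apply $\phi_s$ to the homotopy in $Z^h(n-2)$ given by induction.
\end{proof}

\section{The ambient hyperbolic group}

We build the ambient complex from $X^*$ in three steps. Besides the cubical metric we use the \emph{hyperbolic metric}, in which each square of $X^*$ is a regular hyperbolic quadrilateral with angles $2\pi/5$. This metric is locally $\CAT(-1)$ by the girth bound, and hyperplanes are convex in the universal cover $\widetilde X^*$. In particular $\pi_1X^*$ is hyperbolic.

\medskip
\noindent\emph{Step 1. Colouring.}
Call a hyperplane \emph{ordinary} if it is not dual to lifts of $t$. A combinatorial geodesic in $\widetilde X^*$ crosses no hyperplane twice and has no two consecutive $t$--edges. So there is $\rho$, larger than the length of an edge, such that any two points at distance at least $\rho$ are separated by at least $c+2$ ordinary hyperplanes.

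Let $A$ be the stabilizer of a hyperplane $h$. The elements $g\notin A$ with $gh$ within distance $\rho$ of $h$ form finitely many double cosets of $A$. By Theorem~\ref{hyp}(1), some finite index subgroup containing $A$ avoids them. Intersecting normal cores gives a finite cover $B'\to X^*$ in which distinct hyperplanes of $\widetilde X^*$ within distance $\rho$ have distinct images. Number the ordinary hyperplanes of $B'$ from $1$ to $k$. Call these numbers \emph{colours}, and pull them back to the hyperplanes and dual edges of complexes mapping to $B'$. The half-edges at a vertex have distinct colours.

The edges of colour $l$ form a mod $2$ cocycle. Let $B\to B'$ be a finite connected cover on which all these cocycles are coboundaries. We obtain functions $\chi_l\colon B\to[-1,1]$ which are affine on cells in cubical coordinates, equal $\pm1$ on vertices, and change sign exactly along the edges of colour $l$.

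\medskip
\noindent\emph{Step 2. Thickening.}
A \emph{position} is an element of $P=\{1,\dots,k\}\times\{\pm1\}$. A point $z$ \emph{sees} the position $(l,\epsilon)$ if $\epsilon\chi_l(z)>0$. A vertex sees $k$ positions, and an edge path of length $n$ sees at most $k+n$.

Fix a finite field $\F$ with more than $2k+2|S|+4$ elements, and put $\Sigma=\F^P$. For a complex $Z$ mapping to $B$, define
\[
V(Z)=(\Sigma\times Z)/\!\sim,\qquad (\sigma,z)\sim(\sigma',z)\iff \sigma,\sigma'\text{ agree at all positions seen by }z.
\]
The image $Z_\sigma$ of $\{\sigma\}\times Z$ is an embedded copy of $Z$, called an \emph{apartment}. For a loop $\gamma$ in $Z$ we write $\gamma_\sigma$ for its copy in $Z_\sigma$.

Subdivide each square of $B$ into four. Then $V=V(B)$ is a connected square complex. Over an original vertex of $B$ the link is unchanged. Over the midpoint of an edge or the centre of a square it is a complete bipartite graph, and all angles there are $\pi/2$. Hence $V$ is non-positively curved in the cubical metric and locally $\CAT(-1)$ in the hyperbolic metric. The link of an apartment is the whole link at vertices of the first kind and a full subgraph at the others. So apartments are locally convex in both metrics.

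\medskip
\noindent\emph{Step 3. Coded doubling.}
Identify $P\sqcup\{*\}$ with a subset of $\F$. A \emph{codeword} is a polynomial $q$ over $\F$ of degree at most $k+c$. Its restriction to $P$ is an element of $\Sigma$, also written $q$. Fix a surjection from $\F$ to the set of symbols
\[
(S\times\{1,2\})\sqcup\{u,u^{-1},v,v^{-1}\},
\]
and call the image of $q(*)$ the \emph{class} of $q$. By interpolation:
\begin{enumerate}
\item[(C1)] every class contains a codeword with prescribed values at any $k+c$ or fewer positions;
\item[(C2)] distinct codewords agree at no more than $k+c$ positions.
\end{enumerate}
If $q$ has class $u^{\pm1}$ or $v^{\pm1}$, put $E_q=B_q$. If $q$ has class $(s,i)$, let $E_q$ be the part of $B_q$ lying over $X^i$. Each $E_q$ is locally convex in the cubical metric. Define
\[
Y=(V\times\{0,1\})\cup\bigsqcup_q\,(E_q\times[0,1]),\qquad\Gamma=\pi_1Y,
\]
where both ends of each cylinder are attached by inclusion. We call $V\times\{0\}$ and $V\times\{1\}$ the two \emph{floors}, and the edges running between them \emph{vertical}.

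\begin{prop}[hyperbolicity]\label{ambient}
The space $Y$ is a compact, non-positively curved, $3$--dimensional cube complex, and $\Gamma$ is hyperbolic.
\end{prop}

\begin{proof}
The attaching maps are local isometries, which gives the first statement. It also shows that the edge groups are quasiconvex in the hyperbolic group $\pi_1V$. Edges of the Bass--Serre tree at a vertex correspond to pairs consisting of a codeword $q$ and a component of the preimage of $E_q$ in $\widetilde V$. By Theorem~\ref{hyp}(2), it suffices to show that no $1\ne g\in\pi_1V$ preserves two such pairs.

Suppose that $g$ does, with codewords $q$ and $q'$. In the hyperbolic metric $g$ has a unique axis, and this axis lies in every nonempty closed convex $g$--invariant set. In particular it lies in a lift of $B_q$ and in a lift of $B_{q'}$.

Assume $q\ne q'$. A segment of the axis of length $\rho$ projects to a geodesic in $\widetilde B$, and $q,q'$ agree at every position seen by a point of this geodesic. It crosses at least $c+2$ ordinary hyperplanes. These have distinct colours, and the geodesic sees both positions of each. It sees a position of every other colour unless it lies in a hyperplane of that colour, and it lies in at most one hyperplane. So it sees at least $k+c+1$ positions, contradicting (C2).

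Assume $q=q'$. Distinct lifts of $B_q$ are disjoint, so the two lifts coincide. Then $q$ has class $(s,i)$, and $g$ preserves two components of the preimage of $X^i$ in $\widetilde B$. These are vertices at distance at least $2$ in the tree dual to the $t$--hyperplanes. So $g$ preserves two disjoint $t$--hyperplanes, and both contain its axis. This is absurd.
\end{proof}

There is a projection $Y\to B$ which collapses the vertical edges. For a local isometry $Z\to B$, let $Y(Z)$ be the pullback. It consists of two copies of $V(Z)$ joined by cylinders. Each of its links is the full subcomplex of a link of $Y$ spanned by the vertical directions and the directions projecting into $Z$. So $Y(Z)\to Y$ is a local isometry.

\section{Dehn functions of the finitely presented subgroups}

In this section we associate to a finitely presented subgroup $H=\langle u,v\rangle\le G$ a subgroup $K=K_1*_CK_2$ of $\Gamma$. We show that $K_1,K_2$ are finitely presented and that $C$ is finitely generated, and we estimate the distortion of $C$. Constants may now depend on $H$.

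\subsection{The subgroups}

Write $u$ and $v$ as words of length at least $2$ in $S$. Let $\Omega_0$ be a wedge of two circles, subdivided and labelled by these words, so that $\pi_1\Omega_0=F=F(u,v)$. Let $\Omega$ be obtained by doubling every edge of $\Omega_0$. Send the two copies of an $s$--edge on the $i$th circle to the petals $(s,i,1)$ and $(s,i,2)$ of $O$. This defines an immersion $\Omega\to O$.

Let $Z^*\to X_\Omega^*$ be the pullback of the cover $B\to X^*$, so that $Z^*\to B$ is a local isometry. Choose a component $\Omega'\times[0,1]$ of the preimage of $\Omega\times[0,1]$. For $i=1,2$, let $Z^i$ be the adjacent component of the preimage of $X^i_\Omega$.

The preimage of $\Omega'\times(0,1)$ in $Y(Z^*)$ has the form $Y'\times(0,1)$. Here $Y'$ consists of two copies of $V(\Omega')$, joined by a cylinder $\Omega'\times[0,1]$ for each codeword of class $u^{\pm1}$ or $v^{\pm1}$. The maps $Y'\to Y(Z^i)$ are local isometries. Choose a base point on floor $0$ of $Y'$, over the wedge point of $\Omega_0$. Let $D,\Gamma_1,\Gamma_2$ be the fundamental groups of the corresponding components of $Y',Y(Z^1),Y(Z^2)$. Cutting $Y(Z^*)$ along the $t$--edges exhibits it as a graph of spaces, so
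\[
\Gamma_1*_D\Gamma_2\le\Gamma .
\]

Define $\mu(q)\in G$ to be $s$ if $q$ has class $(s,i)$, and otherwise to be the element $u^{\pm1}$ or $v^{\pm1}$ named by the class. There are two homomorphisms $\alpha,\beta\colon\Gamma\to G$. The first reads the labels along the projection of a loop to $X^*$. The second reads $\mu(q)$ on each vertical edge from floor $0$ to floor $1$ in the cylinder of $q$, and ignores the edges in the floors. Put
\[
K_i=\{g\in\Gamma_i:\alpha(g)=\beta(g)\},\qquad C=\{g\in D:\alpha(g)=\beta(g)\}.
\]
Since $K_i\cap D=C$, the normal form theorem shows that $K=K_1*_CK_2$ is a subgroup of $\Gamma$.

\subsection{The vertex groups}

Fix $i$ and write $Z=Z^i$, a finite cover of $X_\Omega$. Let $Z[l]$ be the result of deleting the open cells which meet hyperplanes of colour $l$. Lemma~\ref{robust} applies to $Z[l]$. Let $\overline V$ be the pullback to $V(Z)$ of the level cover. It is covered by the apartments $\overline Z_\sigma$ and contains $V(Z^h)$ at level $1$. Let $V^+$ be $V(Z^h)$ with a disc attached along $\gamma_\sigma$, for every $\sigma\in\Sigma$ and every horizontal loop $\gamma$ which is null-homotopic in $Z$.

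Our first lemma says that all relations in $\overline V$ come from apartments. It is an analogue of the Solomon--Tits theorem.

\begin{lem}[apartments]\label{apartments}
The natural map $V^+\to\overline V$ induces an equivalence of fundamental groupoids.
\end{lem}

\begin{proof}
We show that it induces an equivalence between categories of covering spaces. Let $\mathcal E$ be a covering of $V(Z^h)$ to which all the loops $\gamma_\sigma$ lift as loops. By Lemma~\ref{robust}(3), its restriction to $Z^h_\sigma$ has a canonical extension $\mathcal E_\sigma$ over $\overline Z_\sigma$.

Call $\sigma,\sigma'$ \emph{adjacent} if they differ at just one position $(l,\epsilon)$. Then $Z_\sigma\cap Z_{\sigma'}$ is the set $\{\epsilon\chi_l\le0\}$. This set deformation retracts, compatibly with its horizontal part, onto a union of components of $Z[l]$. By Lemma~\ref{robust}(3), the identity of $\mathcal E$ extends uniquely to an isomorphism between $\mathcal E_\sigma$ and $\mathcal E_{\sigma'}$ over $\overline Z_\sigma\cap\overline Z_{\sigma'}$.

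Adjacency makes $\Sigma$ a product of complete graphs. Consider a triangle in which one position varies, or a square in which two positions vary. We claim that every component of the intersection of the corresponding apartments of $\overline V$ meets $V(Z^h)$. For one position this was just shown. For two positions of different colours, move to a vertex of $Z$ and then follow edges of neither colour to level $1$. This is possible because three $s$--edges of distinct colours issue from each vertex, for each $s$. For the two positions of one colour, the intersection is a union of hyperplanes of $\overline Z$, and the last assertion of Lemma~\ref{robust} applies. It follows that the composite of our isomorphisms around the triangle or square is the identity on that intersection.

The apartments containing a given cell of $\overline V$ are those with prescribed values at certain positions. They form a product of complete graphs, which is connected and becomes simply connected when its triangles and squares are filled. So the $\mathcal E_\sigma$ are canonically identified over each cell, and they glue to a covering of $\overline V$. A morphism between two coverings $\mathcal E$ extends uniquely over each apartment. The extensions agree on intersections of adjacent apartments, so they glue as well.
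\end{proof}

\begin{prop}[finite presentability]\label{fp}
The group $K_i$ is finitely presented.
\end{prop}

\begin{proof}
\emph{A model for $K_i$.} Let $\overline Y$ be the cover of $Y(Z)$ whose floors are copies of $\overline V$, and in which a vertical edge of $q$ joins level $g$ on floor $0$ to level $\mu(q)^{-1}g$ on floor $1$. This is a cover because left and right multiplication commute. A loop $\gamma$ carries level $1$ to level $\beta(\gamma)^{-1}\alpha(\gamma)$, so $K_i$ is the fundamental group of a component of $\overline Y$.

The cylinders of $\overline Y$ are copies of $\overline Z\times[0,1]$. By Lemma~\ref{robust}(3), we may replace each by $Z^h\times[0,1]$ without changing the fundamental groupoid. Its end on floor $1$ lies at level $\mu(q)^{-1}$. Choose a word $\omega(q)$ in $S$ for $\mu(q)$, with $\omega(q)=s$ for class $(s,i)$. Sliding along the transport edges homotopes this end to the map $\phi_{\omega(q)}$ into level $1$.

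By Lemma~\ref{apartments}, $K_i$ is therefore the fundamental group of a component of the following complex $W$. It has two floors, each a copy of $V^+$. For each of the finitely many codewords $q$ involved, it has a cylinder $Z^h\times[0,1]$ which freely homotopes each loop $\gamma_q$ on floor $0$ to $\phi_{\omega(q)}(\gamma)_q$ on floor $1$. Let $W_0\subset W$ be the compact subcomplex in which we keep only the discs along the loops $r_\sigma$ with $r\in R$. By Lemma~\ref{relations}, it suffices to prove the following.

\smallskip
\noindent\emph{Claim.} For all $r\in R$, all $\sigma\in\Sigma$ and all words $\omega$, the loop $\phi_\omega(r)_\sigma$ on either floor is null-homotopic in $W_0$.
\smallskip

We use induction on $n=|\omega|$, the case $n=0$ being the definition of $W_0$. Let $\omega=\omega's$. By the inductive hypothesis, the inclusion of $Z^h$ in any apartment on either floor extends to a map $Z^h(n-1)\to W_0$.

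\smallskip
\emph{Changing the apartment.} Suppose that $\sigma,\sigma'$ differ only at a position $(l,\epsilon)$ not seen by $r$. Then $r$ lies in a component of $Z[l]$ on which $\chi_l=-\epsilon$. Choose transports $\phi'$ on $Z[l]$. The loop $\phi'_\omega(r)$ lies in the same component, so
\[
\phi'_\omega(r)_\sigma=\phi'_\omega(r)_{\sigma'}.
\]
By Lemma~\ref{compare}(2), this loop is freely homotopic in $W_0$ to both $\phi_\omega(r)_\sigma$ and $\phi_\omega(r)_{\sigma'}$. We may therefore alter $\sigma$ arbitrarily at the positions not seen by $r$. Since $r$ sees at most $k+c$ positions, (C1) allows us to assume that $\sigma$ is a codeword $q$ of any class we wish.

\smallskip
\emph{Shortening $\omega$.} On floor $1$, take $q$ of class $(s,i)$. Its cylinder homotopes $\phi_\omega(r)_q$ to $\phi_{\omega'}(r)_q$ on floor $0$, which is null-homotopic by induction. On floor $0$, take $q$ of class $(s^{-1},i)$. Its cylinder homotopes $\phi_\omega(r)_q$ to $\phi_{s^{-1}}\phi_s\phi_{\omega'}(r)_q$ on floor $1$. By Lemma~\ref{compare}(1) this is freely homotopic to $\phi_{\omega'}(r)_q$, and induction applies again.
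\end{proof}

\subsection{The edge group}

On $D$, the maps $\alpha$ and $\beta$ lift to homomorphisms $\tilde\alpha,\tilde\beta\colon D\to F$. The first is induced by $Y'\to\Omega'\to\Omega_0$. The second reads the classes $u^{\pm1},v^{\pm1}$ as elements of $F$. Thus $C$ is the preimage under $(\tilde\alpha,\tilde\beta)$ of the group $M$ of Lemma~\ref{lengths}(2).

\begin{prop}[finite generation]\label{fg}
The group $C$ is finitely generated.
\end{prop}

\begin{proof}
We first show that $\widetilde C=\{g\in D:\tilde\alpha(g)=\tilde\beta(g)\}$ is finitely generated, by a Morse theory argument in the style of \cite{BB}.

Let $T$ be the universal cover of $\Omega_0$, with base vertex $o$. Form the cover $\widehat Y\to Y'$ in which a point carries a \emph{level} in $T$ lying over its image in $\Omega_0$, and a vertical edge of class $\eta$ joins level $\tau$ on floor $0$ to level $\eta^{-1}\tau$ on floor $1$. Then $\widetilde C$ is the fundamental group of a component of $\widehat Y$. Consider only the vertices lying over original vertices of $\Omega'$. Call the copy in an apartment of an unsubdivided edge of $\Omega'$ a \emph{long edge}. Every path between such vertices is homotopic to a concatenation of long edges and vertical edges.

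The \emph{height} of a vertex of level $\tau$ is the distance from $o$ to $\tau$. Let $z$ be a vertex whose height exceeds the lengths of both circles of $\Omega_0$. The geodesic from $o$ to its level $\tau$ passes through $\eta o$ for exactly one $\eta\in\{u^{\pm1},v^{\pm1}\}$. Multiplication by $\eta^{-1}$ lowers both $\tau$ and its neighbour towards $o$, while the other three generators raise $\tau$. So the following edges descend from $z$, and all others ascend:
\begin{itemize}
\item the long edges over two edges $e_1,e_2$ of $\Omega'$, which have distinct colours;
\item the vertical edges of the codewords through $z$ in one particular class.
\end{itemize}
If such a codeword contains such a long edge, then the two edges span a square whose other vertices are lower than $z$.

These squares connect the set of descending edges. Indeed, by (C1) each descending long edge lies in a descending codeword. Given two descending codewords, (C1) provides a third which agrees with the first along $e_1$ and with the second along $e_2$. Hence a path with a local maximum at $z$ can be homotoped there to pass through lower vertices only. Every based loop is therefore homotopic into a fixed compact subcomplex, and $\widetilde C$ is finitely generated.

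Now let $I\le F\times F$ be the image of $(\tilde\alpha,\tilde\beta)$. Loops in one apartment show that $I$ contains $F'\times1$, where $F'=\tilde\alpha(\pi_1\Omega')$ has finite index in $F$. Loops of two vertical edges at the base point show that $I$ contains $(1,w)$ for every $w$ of even length. So $I$ has finite index, and $I\cap M$ is finitely generated. The kernel of $C\to I\cap M$ lies in $\widetilde C$, and $\widetilde C\le C$. Thus $C$ is generated by $\widetilde C$ and finitely many further elements.
\end{proof}

\begin{prop}[distortion]\label{distortion}
There is $L$ with the following property. For each word $w$ in $u,v$ which is trivial in $H$, there is $g\in C$ with
\[
|g|_C\ge \tfrac1L\Area_H(w)-L\qquad\text{and}\qquad |g|_{K_i}\le L^{1+|w|+\Area_G(w)}\quad(i=1,2).
\]
\end{prop}

\begin{proof}
The subgroup $F'$ has finite index in $F$. After multiplying $w$ by one of finitely many words which are trivial in $H$, we may assume that $w\in F'$. This changes lengths and areas by a bounded amount. There is then a based loop $\gamma$ in $\Omega'$ of length $O(|w|)$ which maps to $w$. Let $g=\gamma_\sigma$, where $\sigma$ is a fixed apartment through the base point. Then $(\tilde\alpha,\tilde\beta)(g)=(w,1)$, so $g\in C$. The homomorphism $C\to M$ is Lipschitz, and Lemma~\ref{lengths}(2) gives the first inequality.

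In $\Gamma_i$, the element $g$ is represented by the parallel loop in $Z^i_\sigma$. It lies in the kernel $N_i$ of $\pi_1Z^i_\sigma\to G$, and $N_i\le K_i$. The group $N_i$ has finite index in the kernel of $\pi_1X_\Omega\to G$, which is finitely generated by Lemma~\ref{robust}(3). So Lemma~\ref{lengths}(1) bounds $|g|_{N_i}$, and hence $|g|_{K_i}$, as required.
\end{proof}

\section{The Main Theorem and open questions}

The group $\Gamma$ of Section~4 was built from $G$ alone. It remains to choose the subgroup $H$ in Section~5.

\begin{thm}[main theorem]\label{mainthm}
The group $\Gamma$ is hyperbolic and is the fundamental group of a compact, non-positively curved, $3$--dimensional cube complex. For every recursive function $f$, it contains a finitely presented subgroup $K$ with $f\preceq\delta_K$.
\end{thm}

\begin{proof}
The first statement is Proposition~\ref{ambient}. For the second, we may assume that $f$ is non-decreasing and positive. Put $e_n=2^{2^n}$. Apply Lemma~\ref{area} to the recursive function $nf(e_{n+1})$, to obtain $H\le G$ and words $w_n$. Let $K=K_1*_CK_2\le\Gamma$ be the corresponding subgroup. It is finitely presented by Propositions~\ref{fp} and~\ref{fg}.

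Let $g_n\in C$ be the element associated to $w_n$ by Proposition~\ref{distortion}. Since $|w_n|+\Area_G(w_n)$ is polynomially bounded, for all large $n$ we have
\[
|g_n|_{K_1}+|g_n|_{K_2}+2\le e_n\qquad\text{and}\qquad |g_n|_C\ge f(e_{n+1}).
\]
Let $\delta\sim\delta_K$ be as in Lemma~\ref{lengths}(3). For large $n$ and $e_n\le x\le e_{n+1}$,
\[
\delta(x)\ge\delta(e_n)\ge f(e_{n+1})\ge f(x).\qedhere
\]
\end{proof}

\begin{cor}[Artin groups, linear groups and membership]\leavevmode
\begin{enumerate}
\item There are a right-angled Artin group $A$ and an integer $n$ such that, for every recursive $f$, both $A$ and $\mathrm{SL}_n(\Z)$ contain finitely presented subgroups whose Dehn functions dominate $f$.
\item The hyperbolic group $\Gamma$ contains a finitely presented subgroup with unsolvable membership problem.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorem~\ref{hyp}(1), since passing to a finite index subgroup preserves the Dehn function. For (2), take $K_1$ for any choice of $H$. An element $g$ of the finitely generated group $\pi_1Z^1_\sigma$ lies in $K_1$ if and only if $\alpha(g)=1$. The image of this group under $\alpha$ has finite index in $G$. It has unsolvable word problem, because $G$ contains every finitely presented group.
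\end{proof}

Our argument loses an exponential in Proposition~\ref{distortion}, and it gives no upper bound for the Dehn functions of $K_1$ and $K_2$.

\begin{ques}[exact Dehn functions]
Which functions are equivalent to Dehn functions of finitely presented subgroups of hyperbolic groups? In particular, does $\exp(x)$ occur?
\end{ques}

The groups $K_i$ are preimages of the diagonal in $G\times G$. The proof of Proposition~\ref{fp} uses both left and right multiplication, and it does not produce normal subgroups.

\begin{ques}[normal subgroups]
Is every group of type $F_3$ the quotient of a hyperbolic group by a finitely presented normal subgroup?
\end{ques}

\begin{ques}[finiteness properties]
Can the subgroups in the Main Theorem be chosen to have finite classifying spaces, if the dimension of the ambient group is allowed to increase?
\end{ques}

\end{document}
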